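\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\sssec}{\subsubsection}
\nc{\on}{\operatorname}
\nc{\ol}{\overline}
\nc{\wh}{\widehat}
\nc{\Fq}{\mathbb F_q}
\nc{\BF}{\mathbb F}
\nc{\BV}{\mathbb V}
\nc{\Flb}{\ol{\mathbb F}_\ell}
\nc{\Qlb}{\ol{\mathbb Q}_\ell}
\nc{\Sht}{\on{Sht}}
\nc{\Bun}{\on{Bun}}
\nc{\Gr}{\on{Gr}}
\nc{\Fl}{\on{Fl}}
\nc{\Ig}{\on{Ig}}
\nc{\DL}{\on{DL}}
\nc{\Av}{\on{Av}}
\nc{\Spec}{\on{Spec}}
\nc{\ind}{\on{ind}}
\nc{\sL}{\mathsf L}
\nc{\sK}{\mathsf K}
\nc{\sI}{\mathsf I}
\nc{\sJ}{\mathsf J}
\nc{\sP}{\mathsf P}
\nc{\sQ}{\mathsf Q}
\nc{\bH}{\mathbf H}
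\nc{\bW}{\mathbf W}
\nc{\CA}{\mathcal A}
\nc{\CC}{\mathcal C}
\nc{\CF}{\mathcal F}
\nc{\CH}{\mathcal H}
\nc{\CL}{\mathcal L}
\nc{\CO}{\mathcal O}
\nc{\CP}{\mathcal P}
\nc{\CR}{\mathcal R}
\nc{\CS}{\mathcal S}
\nc{\CU}{\mathcal U}
\nc{\CY}{\mathcal Y}
\nc{\CZ}{\mathcal Z}
\nc{\fm}{\mathfrak m}
\nc{\cG}{\check G}

\begin{document}

\title[Torsion vanishing for stacks of shtukas]{One-point completions of Igusa varieties and torsion vanishing for stacks of shtukas}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the inverse of the adjoint $L$-factor at any unramified place annihilates the compactly supported cohomology of stacks of shtukas above the middle degree. We prove the function field analog of the torsion vanishing conjecture for Shimura varieties, for all split reductive groups, all levels and all primes $\ell\neq p$.
\end{abstract}

\maketitle

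\section*{Introduction}

\ssec{The vanishing problem}

\sssec{}

This paper is about the degrees in which a system of Hecke eigenvalues can occur in the cohomology of shtukas.

Let $X$ be a smooth, projective, geometrically connected curve over a finite field $\Fq$ of characteristic $p$, with function field $F$. Let $G$ be a split connected reductive group, $N\subset X$ a finite subscheme and $I$ a finite set. Fix a prime $\ell\neq p$ and a ring of coefficients $\Lambda$ over $\mathbb Z_\ell$.

A representation $W$ of $\cG^I$ over $\Lambda$ defines a complex $\CS_W$ on the stack of shtukas
$$\Sht_{G,N,I}/\Xi\to (X-N)^I,$$
see \cite{Va,LaV,Xu1}. Here $\Xi$ is the usual lattice in the adelic center of $G$. We normalize $\CS_W$ to be perverse on the fibers, and we let $H^j_c(W)$ be its compactly supported cohomology on the geometric generic fiber. Thus the middle degree is $j=0$.

\sssec{}

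Let $v$ be a place outside $N$, with residue field of order $q_v$. The spherical Hecke algebra $\CH_v$ acts on $H^j_c(W)$.

If $\Lambda$ is an algebraically closed field, a maximal ideal $\fm\subset\CH_v$ has a Satake parameter $t\in\check T(\Lambda)$. One calls $\fm$ \emph{generic} if $\alpha(t)\neq q_v$ for all roots $\alpha$ of $\cG$.

For certain unitary Shimura varieties, Caraiani and Scholze \cite{CS1,CS2} proved that generic ideals do not occur in compactly supported cohomology above the middle degree. Hamann and Lee conjectured that this holds for all Shimura varieties \cite[Conjecture 1.2]{HL}. Our main result is the corresponding statement over function fields.

\begin{thm} \label{t:generic}
Let $\Lambda$ be $\Flb$ or $\Qlb$, and assume that $W$ has a good filtration. If $\fm$ is generic, then
$$H^j_c(W)_\fm=0\quad\text{for } j>0.$$
\end{thm}

There is no restriction on $G$, $N$, $p$ or $\ell$. A good filtration is a filtration by dual Weyl modules. It always exists in characteristic $0$. It also exists for external products of minuscule representations, which is the case parallel to Shimura varieties.

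By Verdier duality, the generic part of the ordinary cohomology vanishes below the middle degree whenever $W$ has a Weyl filtration.

\sssec{An explicit annihilator}

Let $L_v\in\CH_v$ be the Hecke operator with Satake transform
$$\det(1-q_v^{-1}\on{Ad}(t))=(1-q_v^{-1})^{\on{rk}G}\prod_\alpha(1-q_v^{-1}\alpha(t)).$$
This is the inverse of the adjoint $L$-factor at $s=1$.

Let $E$ be a finite extension of $\mathbb Q_\ell$ containing $q^{1/2}$ and the $p$-th roots of unity. Let $\CO$ be its ring of integers, $\varpi$ a uniformizer and $\BF=\CO/\varpi$. The next statement involves no localization.

\begin{thm} \label{t:kill}
Let $\Lambda$ be $\CO/\varpi^n$, $\CO$ or $E$. Let $W$ be finite and free over $\Lambda$, and in the first two cases assume that $W/\varpi$ has a good filtration. Then
$$L_v\cdot H^j_c(W)=0\quad\text{for all } j>0 \text{ and all } v\notin N.$$
\end{thm}

In characteristic $0$ this can be combined with the theory of weights.

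\begin{cor} \label{c:tempered}
Let $\Lambda=\Qlb\simeq\mathbb C$. If the Satake parameter of $\fm$ lies in a compact subgroup, then $H^j_c(W)_\fm=0$ for all $j\neq0$. In particular, elliptic Langlands parameters contribute only to the middle degree.
\end{cor}

\begin{rem}
Like the conjecture for non-compact Shimura varieties, Theorem \ref{t:generic} is one-sided. We prove nothing about $H^j_c(W)$ for $j<0$ with torsion coefficients.
\end{rem}

\ssec{Comparison with earlier work}

\sssec{}

For Shimura varieties, results of this type are due to Boyer \cite{Bo}, Caraiani--Scholze, Koshikawa \cite{Ko} and Hamann--Lee, among others. Yang and Zhu \cite{YZ} proved the conjecture in abelian type, for $p>2$ and $\ell$ larger than the Coxeter number, using the unipotent categorical local Langlands correspondence. For certain unitary Shimura varieties, it is shown in \cite{AHTW} that a bounded power of an explicit Hecke operator kills the cohomology above the middle degree.

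From these works we take the general plan: Artin vanishing on partial compactifications of Igusa varieties, followed by a local argument. As in \cite{YZ}, we work on the special fiber and use costandard filtrations.

\sssec{}

For shtukas, the cohomology with $\Qlb$-coefficients was studied in detail for $GL_r$ with two legs \cite{Dr,LaL} and for $PGL_2$ \cite{YuZ}. For general $G$, V.~Lafforgue and Zhu \cite{LZ} express the contribution of an elliptic parameter through a representation of its centralizer. When the centralizer is central, their method reduces the question of degrees to the case of no legs. Otherwise it does not.

Finiteness and smoothness of the cohomology are due to Xue \cite{Xu1,Xu2}. A function field version of Igusa stacks was introduced by Li-Huerta \cite{LH}. We know of no earlier proof of Theorem \ref{t:generic} or Corollary \ref{c:tempered} for general $G$ and $N$.

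\sssec{}

The obstacle to imitating the number field argument is the lack of a Baily--Borel compactification. Stacks of shtukas are not of finite type, and their truncations are not proper. The compactifications of \cite{Dr,LaL,ND} are of toroidal nature, and are hard to control in the presence of a level.

\ssec{The geometric input}

\sssec{}

Let $w$ be an element of the extended affine Weyl group at $v$, of length $|w|$. Let $\Sht_{\leq w}$ be the stack of shtukas with level $N$, Iwahori level at $v$, and a single modification, located at $v$ and bounded by $w$. Let $j_w:\Sht_w\to\Sht_{\leq w}$ be the open stratum.

\begin{thm} \label{t:Artin}
We have $H^j_c(\Sht_{\leq w},(j_w)_*\BF)=0$ for $j>|w|$.
\end{thm}

\sssec{}

To prove this, we embed the moduli of bundles with infinite level into a projective space by means of the Sato Grassmannian. We then allow a shtuka to degenerate to the \emph{vertex} of the affine cone. In this way each Igusa variety acquires one new point and becomes affine.

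The resulting stack is neither of finite type nor separated. However, it satisfies the valuative criterion of properness for valuations of rank one whose generic point is a genuine shtuka. By the arc-descent of Bhatt and Mathew \cite{BM}, this suffices to compute cohomology with compact support.

The idea of viewing shtukas inside a Sato Grassmannian goes back to Drinfeld; see also \cite{Di}.

\sssec{}

The local step does not use a categorical Langlands correspondence. We factor $L_v$ through the cohomology of an auxiliary complex, and we bound this cohomology by Theorem \ref{t:Artin} and the Iwahori--Whittaker model of the Satake category \cite{BGMRR}.

\ssec{Structure of the paper}

In Sect.~\ref{s:setup} we fix notation and recall the results of Xue. In Sect.~\ref{s:cone} we add the vertex and prove the valuative criterion. In Sect.~\ref{s:Artin} we prove Theorem \ref{t:Artin}. Sect.~\ref{s:Whit} contains the local step, and Sect.~\ref{s:proofs} completes the proofs.

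\ssec{Conventions}

We set $k=\ol{\mathbb F}_q$ and write $\tau$ for the $q$-Frobenius. Cohomology is geometric, functors on sheaves are derived, and Tate twists are omitted. Unless stated otherwise, $\Lambda=\CO/\varpi^n$.

Constructible complexes on quotients of loop groups are assumed to have bounded support and to come from finite-dimensional quotients. We fix $T\subset B\subset G$, with Weyl group $\bW$. Compact induction to $G(F_v)$ is denoted by $\ind$.

\section{Shtukas with a leg at a fixed place} \label{s:setup}

\ssec{The loop group}

\sssec{}

Choose a uniformizer $z\in F$ at $v$. For an $\Fq$-algebra $R$, set
$$\sL(R)=G(F_v\wh\otimes R),\qquad \sK(R)=G(\CO_v\wh\otimes R).$$
Let $\sI\subset\sK$ be the preimage of $B$. Put $\Gr=\sL/\sK$ and $\Fl=\sL/\sI$, with projection $\pi:\Fl\to\Gr$.

Over $k$, the group $\sL$ is a product of $\deg(v)$ copies of the usual loop group. Let $\widetilde\bW$ be its extended affine Weyl group; $\tau$ acts on it. For $w\in\widetilde\bW$, let $\Fl_w\subset\Fl_{\leq w}$ be the Schubert cell and the Schubert variety, and let $\sL_w\subset\sL_{\leq w}$ be their preimages in $\sL$.

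\sssec{} \label{sss:C}

Take $\Lambda=\BF$, and let $\nabla_w$ be the $*$-extension of $\BF[|w|]$ from $\Fl_w$. Let $\CC\subset D(\sI\backslash\Fl)$ be generated under extensions by the objects $\nabla_w[i]$ with $i\geq0$. An object lies in $\CC$ if and only if its $!$-restriction to each $\Fl_w$ lives in degrees $\leq-|w|$.

We have $\nabla_w\star\nabla_{w'}\simeq\nabla_{ww'}$ when the lengths add. For a simple reflection $s$, the object $\nabla_s\star\nabla_s$ is an extension of $\nabla_1$, $\nabla_s$ and $\nabla_s[1]$. Hence $\CC$ is closed under convolution.

\ssec{The cohomology functors}

\sssec{}

Let $\underline x$ be the geometric generic point of $X^I$. Consider triples $(y,b,\phi)$ of the following kind:
\begin{itemize}
\item $y$ is a $G$-bundle with level $N$, trivialized on the formal neighborhood of $v$;
\item $b\in\sL$, so that we can form the reglued bundle $yb$;
\item $\phi:yb\dashrightarrow\tau y$ is a modification at $\underline x$, preserving all trivializations.
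\end{itemize}
The group $\sL$ acts on triples by $(y,b)\cdot g=(yg,\,g^{-1}b\tau(g))$.

Let $\sQ\subset\sL$ be a connected subgroup, defined over $\Fq$ and commensurable with $\sK$. Let $\Sht_\sQ$ be the quotient of the space of triples by $\sQ\times\Xi$. It maps to the quotient $\sL/_\tau\sQ$ by $\tau$-conjugation. For a complex $\CF$ on $\sL/_\tau\sQ$, set
$$\bH^W_\sQ(\CF):=R\Gamma_c(\Sht_\sQ,\CF\otimes\CS_W).$$
In particular, this is defined for $\CF$ on $\sQ\backslash\sL/\sQ$. We drop $W$ when $I=\emptyset$.

By base change, these functors are compatible with $!$-direct image along $\sL/_\tau\sQ'\to\sL/_\tau\sQ$ for $\sQ'\subset\sQ$.

\sssec{}

We will use two isomorphisms:
\begin{equation} \label{e:cyclic}
\bH_\sI(\nabla_w\star\CF)\simeq\bH_\sI(\CF\star\nabla_{\tau(w)}),\qquad \CF\in D(\sI\backslash\Fl),
\end{equation}
\begin{equation} \label{e:K to I}
\bH_\sK(\pi_*\CF)\simeq\bH_\sI(\CF),\qquad \CF\in D(\sK\backslash\Fl).
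\end{equation}
Each comes from a universal homeomorphism. In the first case it is the partial Frobenius. In the second it is the map sending an Iwahori structure on $y$ to its Frobenius twist on $\tau y$.

\sssec{}

By Lang's theorem, $\sQ/_\tau\sQ$ is the classifying stack of $Q_v:=\sQ(\Fq)$. Its preimage in $\Sht_\sQ$ is the usual stack of shtukas with level $Q_v$ at $v$.

Let $\Pi$ be the colimit of $R\Gamma_c(-,\CS_W)$ over all levels at $v$. For a smooth representation $\sigma$ of $G(F_v)$, let $H^j_c(W,\sigma)$ be the $j$-th cohomology of the derived coinvariants of $\Pi\otimes\sigma$.

If $\sigma=\ind_{Q_v}\sigma_0$, this is the cohomology at level $Q_v$ with coefficients in the local system $\sigma_0$. Maps between such representations act by Hecke correspondences. In particular, $H^j_c(W)=H^j_c(W,\ind_{K_v}\Lambda)$.

\sssec{} \label{sss:level}

The cohomology at level $N$ is obtained from that at a deeper level by taking derived coinvariants. The same holds for the quotient by $\Xi$. Moreover, the cohomology at level $N$ is a direct summand of the colimit over all levels with the same support as $N$, because the groups involved are pro-$p$.

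Therefore, in order to prove vanishing above a given degree, we may enlarge $N$, pass to infinite level along $N$, or omit $\Xi$.

\ssec{The results of Xue}

\sssec{}

The first result allows us to move the legs.

\begin{thm} \label{t:smooth}
Let $\Lambda$ be $\BF$ or $E$. The cohomology sheaves of the $!$-direct image of $\CS_W$ to $(X-N)^I$ are ind-lisse; that is, their specialization maps are bijective.
\end{thm}

This is \cite[Theorem 4.2.3]{Xu2}. The first version of that paper is written for $\Lambda=E$ and announces the integral case. For finite coefficients see its revised version and \cite{EX}; the required Eichler--Shimura relations and Drinfeld lemma are in \cite{Xu1}.

\begin{cor} \label{c:fusion}
Let $\Lambda=\BF$ and $\CF\in D(\sK\backslash\Gr)$. Then $\bH^W_\sK(\CF)\simeq\bH_\sK(\CF\star\CS_W)$. On the right, $W$ is restricted to the diagonal copy of $\cG$ and placed at one geometric point $\bar v$ over $v$.
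\end{cor}

\begin{proof}
For $\sQ=\sK$, the definition of $\bH^W_\sK(\CF)$ makes sense with $\underline x$ varying in $(X-N)^I$. It gives a complex of sheaves on $(X-N)^I$.

If $\CF$ is perverse, it is a Satake sheaf for additional legs placed at the geometric points over $v$. In this case the specialization maps are isomorphisms by Theorem \ref{t:smooth}. By d\'evissage, they are isomorphisms for all $\CF$.

The fiber at $(\bar v,\dots,\bar v)$ is $\bH_\sK(\CF\star\CS_W)$ by fusion.
\end{proof}

\sssec{} \label{sss:finiteness}

Let $W$ be a finitely generated representation over $\CO$, possibly with torsion. Then $H^j_c(W)$ is the colimit of the finitely generated $\CO$-modules $H^{j,\leq\mu}_c(W)$ attached to the Harder--Narasimhan truncations. We need two facts from \cite[Sects.~3 and 5]{Xu1}:

\smallskip
\noindent(a) The map $H^{j,\leq\mu}_c(W)\to H^j_c(W)$ is injective for all large $\mu$.

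\smallskip
\noindent(b) The torsion of $H^j_c(W)$ has bounded order.

\section{Adding the vertex} \label{s:cone}

In this section and the next one, $I=\emptyset$. Using Sect.~\ref{sss:level}, we assume $N\neq\emptyset$, we work at infinite level along $N$, and we do not divide by $\Xi$.

\ssec{The cone over the moduli of bundles}

\sssec{}

Let $S$ be the union of $v$ and the support of $N$. Let $\Bun^\infty$ be the scheme of $G$-bundles trivialized on the formal neighborhood of $S$. Then
$$\Sht_{\leq w}=\{(y,b)\in\Bun^\infty\times\sL_{\leq w}\mid\tau y=yb\}/\sI.$$

This is a scheme. Each of its quasi-compact open subschemes is a profinite \'etale cover of a quasi-projective scheme, and the stratum $\Sht_w$ has dimension $|w|$ if it is non-empty; see \cite{Va}.

\sssec{}

Fix a closed embedding $G\subset SL_r$. Consider the Tate vector space $\BV=\bigoplus_{u\in S}F_u^r$ over $\Fq$, with its standard lattice $\BV_0$. Let
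$$M=\textstyle\bigwedge^\bullet\big(\BV/\BV_0\oplus\BV^*/\BV_0^\perp\big)$$
be the Fock module over the Clifford algebra of $\BV\oplus\BV^*$. Its vacuum vector $\mathbf 1$ is killed by $\BV_0\oplus\BV_0^\perp$. We recall two standard facts, see \cite{PS} and \cite[Sect.~4]{BD}.

First, consider pairs consisting of a loop $g$ along $S$ and an automorphism $\hat g$ of $M$ such that $\hat g\xi\hat g^{-1}=g(\xi)$ for $\xi\in\BV\oplus\BV^*$. They form a central extension of the loop group by $\mathbb G_m$. Over the arc group it is split by the condition $\hat g\mathbf 1=\mathbf 1$. We denote preimages in this extension by a hat.

Second, the Sato Grassmannian of discrete cocompact subspaces $D\subset\BV$ is a closed subscheme of $\on{Proj}\on{Sym}M$. The embedding sends $D$ to the line of functionals $\theta$ on $M$ such that $\theta\circ\xi=0$ for all $\xi\in D\oplus D^\perp$. If $\theta\neq0$, no other $\xi$ has this property.

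\begin{lem} \label{l:Krichever}
The Krichever map, which sends $y\in\Bun^\infty$ to the space $D(y)\subset\BV$ of sections over $X-S$ of the associated vector bundle, is a closed embedding into the Sato Grassmannian. We have $D(yg)=g^{-1}D(y)$.
\end{lem}

\begin{proof}
For $GL_r$ this is the Krichever correspondence. The image is defined by the closed condition that $D$ be stable under $\Gamma(X-S,\CO_X)$. The bundle is recovered from the graded module $\bigoplus_n D\cap\BV_0(nS)$.

Since $GL_r/G$ is affine, it is the closed orbit of a vector in a representation of $GL_r$. A reduction to $G$ compatible with the trivialization is the same as an extension of this vector from the formal neighborhood of $S$ to a global section of the associated bundle. Such an extension is unique, and its existence is a closed condition.
\end{proof}

\sssec{}

Let $Z\subset\Spec\on{Sym}M$ be the reduced affine cone over $\Bun^\infty$. It is an affine scheme, and $Z-\{0\}$ is a $\mathbb G_m$-torsor over $\Bun^\infty$. Define
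$$\Sht^\square_{\leq w}:=\{(\theta,b)\in Z\times\wh\sL_{\leq w}\mid\tau\theta=\theta b\},\qquad
\Sht^*_{\leq w}:=\Sht^\square_{\leq w}/\,\wh\sI.$$

The scheme $\Sht^\square_{\leq w}$ is affine. When $\theta\neq0$, the equation determines $b$ from its image in $\sL$. So the locus $\theta\neq0$ is a $\wh\sI$-torsor over $\Sht_{\leq w}$, and we obtain an open embedding
$$\jmath:\Sht_{\leq w}\hookrightarrow\Sht^*_{\leq w}.$$

\ssec{The valuative criterion}

\sssec{}

By a \emph{test ring} we mean a complete valuation ring $V$ over $k$, of rank $\leq1$, whose fraction field $C$ is algebraically closed.

\begin{prop} \label{p:val}
Let $V$ be a test ring and $s\in\Sht_{\leq w}(C)$.

\smallskip
\noindent{\em(a)} After enlarging $V$, there is a $V$-point of $\Sht^\square_{\leq w}$ whose generic point lies over $s$.

\smallskip
\noindent{\em(b)} Any two such points differ by a unique element of $\wh\sI(V)$.
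\end{prop}

\ssec{Proof of Proposition \ref{p:val}}

\sssec{}

We may assume that $V$ has rank one. A loop $g$ over $C$ is a collection of matrices of Laurent series. Let $\|g\|$ be the supremum of the absolute values of the coefficients of $g$ and $g^{-1}$. We call $g$ \emph{bounded} if $\|g\|<\infty$.

This norm is submultiplicative, and $\|\tau g\|=\|g\|^q$. A point of $\sL_{\leq w}(C)$ comes from $\sL_{\leq w}(V)$ if and only if its norm is $1$.

\sssec{} \label{sss:growth}

Both parts rest on the following observation. Let $a_0,a_1,\dots$ be non-negative real numbers of at most exponential growth. Suppose that $a_e^q\leq a_{e+c}$ for some $c\geq0$ and all $e$. Then $a_e\leq1$ for all $e$.

Indeed, $a_e\leq(a_{e+nc})^{1/q^n}$, and the upper limit of the right side is at most $1$.

\sssec{A bounded trivialization}

The $G$-bundle underlying $s$ extends to $X_V$. To see this, choose a reduction to $B$. The induced $T$-bundle extends, because divisors do. Relative to it, the $B$-bundle is given by a unipotent transition function for a cover of $X$ by two affine open subsets. This function becomes integral after conjugation by a sufficiently dominant element of $T(C)$.

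The Iwahori structure extends as well, since $G/B$ is proper. Trivialize the extended bundle along $S$, compatibly with the Iwahori structure. We get a point $y_0\in\Bun^\infty(V)$, which we lift to $\theta_0\in(Z-\{0\})(V)$.

The shtuka structure gives $\tau y_0=y_0b_0$ over $C$. Here $b_0=(b_v,b_N)$, with $b_v\in\sL_{\leq w}(C)$ and $b_N$ an arc along $N$. The loop $b_0$ is bounded, because an isomorphism of vector bundles over $(X-v)_C$ and its inverse become integral after multiplication by a constant.

The given level structure along $N$ differs from that of $y_0$ by an arc $g_N$ with $\tau(g_N)=b_N^{-1}g_N$. Reduce this equation modulo a power of the uniformizers. The largest absolute value $a$ of a coefficient of $g_N$ then satisfies $a^q\leq\|b_N\|\,a$. Hence $g_N$ is bounded.

\sssec{Making the loop integral}

Since $\Fl_{\leq w}$ is proper, we can write $b_v=ch$ with $c\in\sL_{\leq w}(V)$ and $h\in\sI(C)$. Then $\|h\|=\|b_v\|$. The element $g=\tau^{-1}(h^{-1})$ satisfies
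$$g^{-1}b_v\tau(g)=g^{-1}c,\qquad\|g^{-1}c\|=\|g\|=\|b_v\|^{1/q}.$$

Iterating, we obtain elements $g_n\in\sI(C)$ such that
$$\|g_n\|\leq\|b_v\|^{1/(q-1)},\qquad\|g_n^{-1}b_v\tau(g_n)\|=\|b_v\|^{1/q^n}.$$

Replace $C$ by its metric ultrapower: bounded sequences, modulo those that tend to $0$ along a fixed non-principal ultrafilter. The sequence $(g_n)$ then defines a bounded element $g_v\in\sI(C)$, and $g_v^{-1}b_v\tau(g_v)$ has norm $1$. Lift this last element to $b\in\wh\sL_{\leq w}(V)$.

\sssec{End of the proof of (a)}

Put $g=(g_v,g_N)$. The point $y=y_0g$ is a trivialization of $s$, and $\tau y=yb$. Hence a non-zero multiple $\theta$ of $\theta_0g$ satisfies $\tau\theta=\theta b$. It remains to see that $\theta$ is integral.

Let $M^{\leq e}\subset M\otimes V$ be the part of exterior degree $\leq e$. It is spanned by the vectors $\xi_1\cdots\xi_i\mathbf 1$, where $i\leq e$ and the $\xi$'s are integral elements of $\BV_C\oplus\BV_C^*$. Let $a_e$ be the supremum of $|\theta|$ on $M^{\leq e}$.

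We have $g(\xi_1\cdots\xi_i\mathbf 1)=g(\xi_1)\cdots g(\xi_i)\mathbf 1$, and $\theta_0$ is integral. So $a_e=O(\|g\|^e)$.

Choose $c$ with $b\mathbf 1\in M^{\leq c}$. As $b$ is integral, $bM^{\leq e}\subset M^{\leq e+c}$. The module $M^{\leq e}$ has a basis defined over $\Fq$, so the equation $\tau\theta=\theta b$ gives $a_e^q\leq a_{e+c}$. By Sect.~\ref{sss:growth}, $\theta\in Z(V)$.

\sssec{Proof of (b)}

We first show that if $\theta\in Z(V)$ is non-zero, then the corresponding $D\subset\BV_C$ consists of series with bounded coefficients.

For $m\in M$, the functional $\xi\mapsto\theta(\xi m)$ on $\BV^*_C$ is an element $d_m\in\BV_C$ with integral coefficients. It kills $D^\perp$, so $d_m\in D$. If $\xi$ kills every $d_m$, then $\theta\circ\xi=0$, and hence $\xi\in D^\perp$. Since $D$ is discrete, it follows that the $d_m$ span $D$.

Now let $(\theta,b)$ and $(\theta',b')$ be two points as in (a). Over $C$ they differ by a unique element $(g,\zeta)\in\wh\sI(C)=\sI(C)\times C^\times$, and $D'=g^{-1}D$.

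Choose $r$ elements of $D$ that trivialize the vector bundle generically. They and their images in $D'$ express $g$ as a ratio of two matrices of bounded series. Laurent series whose coefficients grow at most exponentially form a field. So the coefficients of $g$ grow at most exponentially.

Let $a_e$ be the largest absolute value of a coefficient of $g$ modulo $z^{e+1}$. In $\sL(C)$ we have $\tau(g)=b^{-1}gb'$, with $b$ and $b'$ integral. This gives $a_e^q\leq a_{e+c}$ for some $c$. By Sect.~\ref{sss:growth}, $g\in\sI(V)$.

Finally, $b'=\zeta^{q-1}g^{-1}b\tau(g)$ in $\wh\sL$, so $\zeta$ is a unit. \qed

\ssec{Cohomology with compact support}

\sssec{}

We work with quotients $\CY=Y/H$, where $Y$ is a quasi-compact and quasi-separated (qcqs) scheme and $H$ is an affine group scheme. Their cohomology is that of the simplicial scheme $Y\times H^\bullet$. It commutes with filtered colimits of uniformly bounded below complexes.

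Let $\jmath:\CU\to\CY$ be open, and let $f:\CY'\to\CY$ be induced by an equivariant map. For a test ring $V$, consider on both sides the groupoid of $V$-points whose generic point lies over $\CU$. We call $f$ a \emph{$\CU$-equivalence} if it is fully faithful on these groupoids, and essentially surjective up to enlarging $V$.

\begin{lem} \label{l:arc}
If $f$ is a $\CU$-equivalence, then $R\Gamma(\CY,\jmath_!\CF)\simeq R\Gamma(\CY',f^*\jmath_!\CF)$ for any bounded complex $\CF$ of $\Lambda$-sheaves on $\CU$.
\end{lem}

\begin{proof}
Call a map $Y_1\to Y_2$ of qcqs schemes over $\CY$ a \emph{cover} if every $V$-point of $Y_2$ with generic point over $\CU$ lifts after enlarging $V$. Let $Y_2^c\subset Y_2$ be the closed complement of the preimage of $\CU$. For a cover, $Y_1\sqcup Y_2^c\to Y_2$ is an arc-cover.

\'Etale cohomology with torsion coefficients satisfies arc-descent \cite[Theorem 5.4]{BM}, and $\jmath_!\CF$ vanishes on schemes over $Y_2^c$. Hence $R\Gamma(-,\jmath_!\CF)$ satisfies descent for our covers.

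It remains to note that $f$ becomes an isomorphism after sheafification for these covers. Indeed, its base change to $Y_2$ has the form $Y_1/H'\to Y_2$. By assumption, the maps $Y_1\to Y_2$ and $Y_1\times H'\to Y_1\times_{Y_2}Y_1$ are covers, and so is the diagonal of the latter.
\end{proof}

\begin{thm} \label{t:compact}
For $\CF\in D(\sI\backslash\Fl_{\leq w})$, we have
$$H^j_c(\Sht_{\leq w},\CF)\simeq H^j(\Sht^*_{\leq w},\jmath_!\CF).$$
\end{thm}

\begin{proof}
Let $U\subset\Sht_{\leq w}$ be a quasi-compact open subscheme. It is profinite \'etale over a quasi-projective scheme. Compactify the latter, and let $\ol U$ be the normalization of the compactification in $U$. Then $\ol U$ satisfies the valuative criterion of properness. Writing $\CF_U$ for extensions by zero of $\CF|_U$, we have
$$R\Gamma_c(U,\CF)=R\Gamma(\ol U,\CF_U).$$

Let $U^\square\subset\Sht^\square_{\leq w}$ be the preimage of $U$. Let $Y_0$ be the graph of $U^\square\to U$, and $Y$ its closure in $\ol U\times\Sht^\square_{\leq w}$. Consider the maps
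\begin{equation} \label{e:roof}
\ol U\longleftarrow Y/\,\wh\sI\longrightarrow\Sht^*_{\leq w}.
\end{equation}

Since $\ol U$ is separated, the preimage of $U^\square$ in $Y$ is $Y_0$. Let us check that the preimage of $U\subset\ol U$ is also $Y_0$.

If not, some valuation ring maps to this preimage with generic point in $Y_0$ and closed point outside it. As $Y_0$ is quasi-compact, a localization of a quotient of this ring has rank one and the same property. So we may take it to be a test ring $V$. The resulting point of $U(V)$ lifts to $U^\square(V)$. By Proposition \ref{p:val}(b), our $V$-point of $\Sht^\square_{\leq w}$ is a translate of this lift. It therefore lies in $U^\square$, a contradiction.

The left map in \eqref{e:roof} is now a $U$-equivalence by Proposition \ref{p:val}. The right one is a $U$-equivalence by the valuative criterion for $\ol U$. Lemma \ref{l:arc} gives
$$R\Gamma_c(U,\CF)\simeq R\Gamma(\Sht^*_{\leq w},\CF_U).$$

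Any two compactifications are dominated by a third. So this isomorphism is independent of $\ol U$ and compatible with enlarging $U$. Taking the colimit over $U$ gives the theorem.
\end{proof}

\section{Artin vanishing} \label{s:Artin}

Here $\Lambda=\BF$. We prove Theorem \ref{t:Artin}, which says that $\bH_\sI(\nabla_w)$ lives in degrees $\leq0$.

\ssec{Reduction to elements of minimal length}

\sssec{} \label{sss:minimal}

We use the reduction method of Deligne and Lusztig, together with the following theorem of He and Nie \cite{HN}; see also \cite[Sect.~2]{He}.

By a sequence of steps $w\mapsto sw\tau(s)$, with $s$ a simple reflection and no step increasing the length, any $w$ can be brought to an element $ux$ of minimal length in its $\tau$-conjugacy class. Here:
\begin{itemize}
\item $u$ lies in the Weyl group $\bW_\sP$ of a standard parahoric subgroup $\sP$;
\item $x$ is $\tau$-straight and has minimal length in $\bW_\sP\,x$;
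\item $\on{Ad}(x)\circ\tau$ permutes the simple reflections of $\bW_\sP$.
\end{itemize}

\sssec{}

We argue by induction on $|w|$. Consider a step $w'=sw\tau(s)\neq w$.

If $|w'|=|w|$, then the two elements are $sw_1$ and $w_1\tau(s)$ for some $w_1$ of length $|w|-1$. In this case $\bH_\sI(\nabla_w)\simeq\bH_\sI(\nabla_{w'})$ by \eqref{e:cyclic}.

If $|w'|=|w|-2$, then \eqref{e:cyclic} gives
$$\bH_\sI(\nabla_w)\simeq\bH_\sI(\nabla_{w'}\star\nabla_{\tau(s)}\star\nabla_{\tau(s)}).$$
The object on the right is an extension of $\nabla_{w'}$, $\nabla_{w'\tau(s)}$ and $\nabla_{w'\tau(s)}[1]$, so the induction hypothesis applies.

Thus we may assume that $w=ux$ is as in Sect.~\ref{sss:minimal}.

\ssec{Passage to the open stratum}

\sssec{}

Let $\Sht^*_w\subset\Sht^*_{\leq w}$ be the locus where $b\in\wh\sL_w$. The next proposition plays the role of the well-positionedness results of Lan and Stroh \cite{LS}.

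\begin{prop} \label{p:open}
We have $R\Gamma(\Sht^*_{\leq w},\jmath_!\nabla_w)\simeq R\Gamma(\Sht^*_w,\jmath_!\BF)[|w|]$.
\end{prop}

\begin{proof}
The map $\Sht^\square_{\leq w}\to\wh\sL_{\leq w}$ is formally \'etale. Indeed, let $\mathfrak a\subset R$ be an ideal of square zero, $b\in\wh\sL_{\leq w}(R)$, and $\bar\theta$ a solution modulo $\mathfrak a$. The Frobenius of $R$ factors through $R/\mathfrak a$. So $\tau\bar\theta$ is a well-defined point of $Z(R)$, and $(\tau\bar\theta)b^{-1}$ is the unique solution lifting $\bar\theta$.

Let $Y$ be any affine scheme formally \'etale over $\wh\sL_{\leq w}\times\wh\sI^{\,n}$. We show that the pullback of $\nabla_w$ to $Y$ is a $*$-extension from the open stratum. It suffices to check that its $!$-restriction to the preimage of $\Fl_{w'}$ vanishes for $w'<w$.

By \cite{KL}, a neighborhood of $\Fl_{w'}$ in $\Fl_{\leq w}$ is a product $\Fl_{w'}\times\Sigma$. Here $\Sigma$ is an affine variety with a base point $i:\{0\}\to\Sigma$. On this neighborhood $\nabla_w$ is pulled back from a complex $\CF$ on $\Sigma$ with $i^!\CF=0$.

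Replace $Y$ by a small affine scheme \'etale over it and lying over this neighborhood, and let $Y_0$ be the fiber over $0$. Locally, the formal completion of $\wh\sL_{\leq w}\times\wh\sI^{\,n}$ along its fiber over $0$ is a constant family over the completion of $\Sigma$. Formally \'etale morphisms deform uniquely. Hence $Y$ and $Y_0\times\Sigma$ have the same completion along $Y_0$, compatibly with the maps to $\Sigma$.

Cohomology with support in the zero locus of a finitely generated ideal is unchanged by completion. This is the theorem of Fujiwara and Gabber, in the form \cite[Theorem 6.4]{BM}. Therefore
$$R\Gamma_{Y_0}(Y,\CF)\simeq R\Gamma_{Y_0}(Y_0\times\Sigma,\CF)\simeq R\Gamma(Y_0,i^!\CF)=0,$$
where the second isomorphism is the K\"unneth formula.

Apply this to $\Sht^\square_{\leq w}\times\wh\sI^{\,n}$ and to its closed subscheme $\theta=0$. The complex $\jmath_!\nabla_w$ is the fiber of the restriction map between the two pullbacks of $\nabla_w$. So it too is a $*$-extension from the open stratum.
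\end{proof}

\ssec{Igusa varieties}

\sssec{} \label{sss:local}

Let $w=ux$ be as in Sect.~\ref{sss:minimal}, and choose a representative $\dot x\in\wh\sL(k)$. Let $G_x\subset\wh\sL(k)$ be the $\tau$-centralizer of $\dot x$, and set $\Gamma=G_x\cap\wh\sP(k)$. This is a profinite group. Put
$$\DL:=\{g\in\sP/\sI\mid g^{-1}\dot x\tau(g)\in\sL_w\}.$$

We need three known results. The first two are stated in the literature for $\sL$. They carry over to $\wh\sL$ because $(q-1)$-st roots of units exist in a test ring.

\smallskip
\noindent(a) Over an algebraically closed field, every point of $\wh\sL_w$ is $\tau$-conjugate to $\dot x$. Moreover, $g^{-1}\dot x\tau(g)\in\wh\sL_w$ implies $g\in G_x\cdot\wh\sP$. See \cite[Theorems 3.5 and 4.8]{He}.

\smallskip
\noindent(b) Let $V$ be a test ring. If $b\in\wh\sL(V)$ is $\tau$-conjugate to $\dot x$ at each geometric point, then the solutions $g\in\wh\sL(V)$ of $b=g^{-1}\dot x\tau(g)$ form a torsor under $G_x$. This is because a Newton stratum in the stack of isocrystals on perfect schemes is a classifying stack \cite[Theorem I.2.1]{FS}.

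\smallskip
\noindent(c) The variety $\DL$ is affine. It is the Deligne--Lusztig variety of $u$ for the reductive quotient of $\sP$, with Frobenius $\on{Ad}(\dot x)\circ\tau$. The element $u$ has minimal length in its twisted conjugacy class, so \cite{BR} applies.

\sssec{}

Define the affine scheme
$$\Ig^*:=\{\theta\in Z\mid\tau\theta=\theta\dot x\}.$$
It consists of the point $0$ and an $\Fq^\times$-cover of the Igusa variety of $\dot x$. The formula $(\theta,g)\mapsto(\theta g,\,g^{-1}\dot x\tau(g))$ defines a map
\begin{equation} \label{e:Igusa}
(\Ig^*\times\DL)/\Gamma\to\Sht^*_w.
\end{equation}

This map is an equivalence on $V$-points for every test ring $V$. Indeed, given $(\theta',b)$, choose $g$ as in (b). By (a), we can multiply $g$ by an element of $G_x$ so that its generic point lies in $\wh\sP$. Then $g\in\wh\sP(V)$, since $\wh\sP$ is closed. Such a $g$ is unique up to $\Gamma$, and $\theta=\theta'g^{-1}$.

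\sssec{Proof of Theorem \ref{t:Artin}}

Let $Y$ be the spectrum of the ring of $\Gamma$-invariant functions on $\Ig^*\times\DL$. The map $\Ig^*\times\DL\to Y$ is integral and surjective, and its geometric fibers are the $\Gamma$-orbits. Let $\jmath:Y^\circ\to Y$ be the complement of the image of $\{0\}\times\DL$.

Since $\Sht_w$ is a scheme, \eqref{e:Igusa} shows that $\Gamma$ acts freely on geometric points over $Y^\circ$. Hence $(\Ig^*\times\DL)/\Gamma\to Y$ is a $Y^\circ$-equivalence. Combining Theorem \ref{t:compact}, Proposition \ref{p:open} and Lemma \ref{l:arc}, we obtain
$$H^j(\bH_\sI(\nabla_w))\simeq H^{j+|w|}(Y,\jmath_!\BF).$$

The schemes $Y^\circ$ and $\Sht_w$ have the same points in every algebraically closed field, functorially in the field. Also $\dim\DL\leq|w|$. So all residue fields of $Y$ have transcendence degree $\leq|w|$ over $k$.

Minimal primes lift along injective ring maps. It follows that every finitely generated subalgebra of $\Gamma(Y,\CO_Y)$ has dimension $\leq|w|$. By Artin's theorem and passage to the limit, torsion sheaves on $Y$ have no cohomology above degree $|w|$. \qed

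\begin{cor} \label{c:C}
For $\CF\in\CC$, the complex $\bH_\sI(\CF)$ lives in degrees $\leq0$.
\end{cor}

\section{Interaction with the Iwahori--Whittaker model} \label{s:Whit}

We return to the setting of Sect.~\ref{s:setup}, with $\Lambda=\CO/\varpi^n$ and $W$ as in Theorem \ref{t:kill}.

\ssec{The Whittaker correspondence}

\sssec{}

Let $\rho$ be the half-sum of the positive coroots. It is a coweight of $G_{\on{ad}}$, so $z^\rho$ acts on $\sL$ by conjugation.

Set $\sK'=z^{-\rho}\sK z^\rho$. Let $\sJ\subset\sK'$ be the corresponding conjugate of the pro-unipotent radical of $\sI$. Let $\sI'\subset\sK'$ be the conjugate of the preimage of the opposite Borel subgroup. Put
$$\sJ_0=\sJ\cap\sK,\qquad m=\dim\sJ/\sJ_0,\qquad m'=\dim\sK/\sJ_0,\qquad d=\dim\sK/\sI.$$

Let $\chi:\sJ\to\mathbb G_a$ be the sum, over the simple roots, of the trace to $\Fq$ of the coefficient of $z^{-1}$. Fix a non-trivial character $\psi$ of $\Fq$. We also write $\psi$ for the resulting character of $J_v$, and $\CL_\psi$ for pullbacks of the Artin--Schreier sheaf along $\chi$.

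\sssec{} \label{sss:clean}

The $\sJ$-orbits on $\Gr$ are those of the points $z^\lambda$. If $\lambda$ is dominant, $\chi$ vanishes on the stabilizer. We then let $\nabla^\psi_\lambda$ be the $*$-extension of the perverse shift of $\CL_\psi$ from the orbit. If $\lambda$ is not dominant, the stabilizer contains a root subgroup on which $\chi$ is non-trivial.

Let $O=\sJ/\sJ_0$ be the orbit of the base point. The only dominant $\lambda$ with $z^\lambda\in\ol O$ is $0$. Hence the $!$- and $*$-extensions of $\CL_\psi$ from $O$ coincide. We denote this sheaf by $\CL$.

The following is \cite[Theorem 3.9]{BGMRR} and its proof, applied to $G_{\on{ad}}$ and translated by $z^{-\rho}$.

\begin{thm} \label{t:IW}
Let $\Lambda$ be $\BF$ or $E$, and let $W_\lambda$ be the dual Weyl module of highest weight $\lambda$. Then $\CL[m]\star\CS_{W_\lambda}\simeq\nabla^\psi_\lambda$. If $\Lambda=E$, this object is also the $!$-extension from its orbit.
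\end{thm}

\sssec{}

Consider the vector
$$f=\sum_{g\in J_v/J_{0,v}}\psi(g)^{-1}[gK_v]\in\ind_{K_v}\Lambda.$$
It defines a map $\beta:\ind_{J_v}\psi\to\ind_{K_v}\Lambda$. The purpose of this section is the following statement.

\begin{thm} \label{t:beta}
The map $\beta:H^j_c(W,\ind_{J_v}\psi)\to H^j_c(W)$ is zero for $j>0$.
\end{thm}

\sssec{}

Let $\Av$ be the left adjoint of the functor that forgets $\sK$-equivariance, and put $\CA=\Av(\CL)$. Explicitly, $\CA$ is the $!$-direct image of $\CL[2m']$ along $\sJ_0\backslash\Gr\to\sK\backslash\Gr$.

Theorem \ref{t:beta} is the conjunction of the next two propositions.

\begin{prop} \label{p:bound}
The complex $\bH^W_\sK(\CA)$ lives in degrees $\leq0$.
\end{prop}

\begin{prop} \label{p:factor}
For all $j$, the map $\beta:H^j_c(W,\ind_{J_v}\psi)\to H^j_c(W)$ factors through $H^j(\bH^W_\sK(\CA))$.
\end{prop}

\ssec{Proof of Proposition \ref{p:bound}}

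\sssec{}

Filtering by powers of $\varpi$, we may assume $\Lambda=\BF$. By Corollary \ref{c:fusion}, we have to bound $\bH_\sK(\CA\star\CS_W)$.

The restriction of $W$ to the diagonal has a good filtration \cite{Mat}, and $\Av$ commutes with convolution on the right. By Theorem \ref{t:IW}, it suffices to bound $\bH_\sK(\Av(\nabla^\psi_\lambda)[-m])$ for each $\lambda$.

\sssec{}

The $\sJ$-orbit of the base point in the flag variety $\sK'/\sI'$ is the big cell. Let $\kappa$ be the clean extension of $\CL_\psi[d]$ from this cell, regarded as a complex on $\sL/\sI'$.

Let $\nabla'_\lambda$ be the $*$-extension of the constant perverse sheaf on the orbit $\sI'z^\lambda\subset\Gr$. For dominant $\lambda$, the multiplication map
$$\sJ\sI'\times^{\sI'}\sI'z^\lambda\to\sJ z^\lambda$$
is an isomorphism. Hence $\nabla^\psi_\lambda\simeq\kappa\star\nabla'_\lambda$.

The group $\sI'$ is conjugate to $\sI$, so we can identify $\sL/\sI'$ with $\Fl$. Then $\nabla'_\lambda$ becomes $\pi_*\nabla_w$ for some $w$. Put $\CR=\Av(\kappa)[-m]$. By \eqref{e:K to I},
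$$\bH_\sK(\Av(\nabla^\psi_\lambda)[-m])\simeq\bH_\sI(\CR\star\nabla_w).$$
In view of Corollary \ref{c:C} and Sect.~\ref{sss:C}, the proposition follows from:

\begin{lem}
The object $\CR$ belongs to $\CC$.
\end{lem}

\begin{proof}
For a $\sK$-orbit $\Omega\subset\sL/\sI'$, take a fiber of the $*$-restriction of $\CR$ to $\Omega$ and shift it by $[-\dim\Omega]$. Call the result the normalized stalk. Define the normalized costalk in the same way, using the $!$-restriction.

Let $s$ be a simple reflection of $\sK'$, and $\pi_s$ the corresponding $\mathbb P^1$-fibration on $\sL/\sI'$. We have $(\pi_s)_*\kappa=0$, since the Artin--Schreier sheaf has no cohomology. Hence $(\pi_s)_*\CR=0$, and the same holds for the Verdier dual of $\CR$.

A fiber of $\pi_s$ either lies in one $\sK$-orbit, or meets two orbits in a point and an affine line. In the first case the stalk and the costalk on that orbit vanish. In the second case the two orbits have equal normalized stalks and equal normalized costalks.

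So both invariants depend only on the image of $\Omega$ in $\sL/\sK'$. They vanish if this image is labeled by a singular coweight, because the first case then occurs for some orbit above it.

The support of $\CR$ lies over the closure of the orbit of the base point of $\sL/\sK'$. That orbit is labeled by $\rho$, and all smaller dominant coweights are singular. On the open orbit of the support, stalk and costalk agree. Therefore each non-zero normalized costalk equals the normalized stalk on the orbit $\Omega_0$ of the base point of $\sL/\sI'$.

Since $\sK\cap\sK'\subset\sI'$, the orbit $\Omega_0$ has dimension $m$ and meets $\sK'/\sI'$ only in the base point. So the stalk of $\Av(\kappa)$ on $\Omega_0$ is the homology of the stabilizer, shifted by $[2m+d]$. The normalized stalk of $\CR$ thus lives in degrees $\leq-d$.

Finally, an $\sI$-orbit has codimension $c\leq d$ in its $\sK$-orbit, and $!$-restriction to it raises the normalized degree by $c$. This gives the criterion of Sect.~\ref{sss:C}.
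\end{proof}

\ssec{Proof of Proposition \ref{p:factor}}

The argument is a variant of the $S=T$ theorem of V.~Lafforgue \cite[Proposition 6.2]{LaV}. All maps are constructed on local stacks and then pulled back to stacks of shtukas.

\sssec{}

Let $\CF$ be the pullback of $\CL$ to $\CP:=\sL/_\tau\sJ_0$. By base change,
$$\bH^W_\sK(\CA)\simeq\bH^W_{\sJ_0}(\CF)[2m'].$$

Let $\ol\CP$ be the quotient of $\sL\times\ol O$ by the action of $\sJ$ given by
$$(b,g)\cdot h=(h^{-1}b\tau(h),\,h^{-1}g).$$
It is proper over $\sL/_\tau\sJ$. The locus $g\in O$ gives an open embedding $j:\CP\to\ol\CP$.

The sheaf $\CF$ is clean for $j$. Indeed, let $\CL^-$ be the analog of $\CL$ for $\psi^{-1}$. Then $j_!\CF$ is the pullback of $\CL^-\boxtimes\CL$ along
$$\sL\times\ol O\to\ol O\times\Gr,\qquad(b,g)\mapsto(g,\,b\tau(g)).$$
This map is a locally trivial fibration with fiber $\sK$, and $\CL^-\boxtimes\CL$ is clean. So $j_!\CF\simeq j_*\CF$.

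\sssec{}

Consider the closed substacks
$$\CZ_1=\{b\in\sJ\},\qquad\CZ_2=\{b\tau(g)=g\}$$
of $\ol\CP$. Their intersections with $\CP$ are $\CZ_1^\circ=\sJ/_\tau\sJ_0$ and $\CZ_2^\circ=\sK/_\tau\sJ_0$.

There is a proper map $p_1:\CZ_1\to\sJ/_\tau\sJ$. There is also a separated representable map of finite type
$$p_2:\CZ_2\to\sK/_\tau\sK,\qquad(b,g)\mapsto g^{-1}b\tau(g).$$

Regard $\psi$ as a local system on $\sJ/_\tau\sJ$. We choose the sign convention for the Artin--Schreier sheaf so that $\CF|_{\CZ_1^\circ}\simeq p_1^*\psi$. Note that $\CF|_{\CZ_2^\circ}\simeq\Lambda$.

\sssec{}

The sheaf $\CF$ is a clean extension from $\sJ\sK$, in which $\sJ$ is smooth of codimension $m'$. The Gysin map, followed by restriction to $\CZ_2$, gives
\begin{equation} \label{e:through}
p_1^*\psi\longrightarrow j_*\CF[2m']\simeq j_!\CF[2m']\longrightarrow j_!\Lambda_{\CZ_2^\circ}[2m'].
\end{equation}

The map $p_2|_{\CZ_2^\circ}$ is smooth of relative dimension $m'$, so it has a trace map. Pullback along $p_1$, the maps \eqref{e:through} and this trace give
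\begin{equation} \label{e:composite}
H^j_c(W,\ind_{J_v}\psi)\to H^j(\bH^W_\sK(\CA))\to H^j_c(W).
\end{equation}
It remains to identify the composite with $\beta$.

\sssec{}

The composite \eqref{e:through} factors through the restriction of $p_1^*\psi$ to
$$\CZ_1\cap\CZ_2=J_v\backslash\ol O(\Fq).$$
Hence \eqref{e:composite} is the Hecke correspondence defined by a map
$$(p_2)_!\big(p_1^*\psi|_{\CZ_1\cap\CZ_2}\big)\to\Lambda$$
of local systems on the classifying stack of $K_v$.

Such a map consists of one functional on $\psi$ for each $J_v$-orbit in $\ol O(\Fq)$, invariant under the stabilizer. By Sect.~\ref{sss:clean}, $\psi$ is non-trivial on the stabilizer of every point outside $O$. So the boundary orbits contribute zero.

On the open orbit, $\sJ$ and $\sK$ meet transversally in $\sJ\sK$ along $\sJ_0$. The Gysin class therefore restricts to the class of $\sJ_0\subset\sK$. On a fiber $\sK/\sJ_0$ of $p_2|_{\CZ_2^\circ}$ this is the class of the reduced finite scheme of $\Fq$-points, because the Lang map is \'etale. Each of these points has trace $1$.

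Thus \eqref{e:composite} is pullback to level $J_{0,v}$ followed by the trace to level $K_v$, which is $\beta$. \qed

\section{The adjoint $L$-factor and proof of the main results} \label{s:proofs}

\ssec{Proof of Theorem \ref{t:kill}}

\sssec{}

Let $\beta':\ind_{K_v}\Lambda\to\ind_{J_v}\psi$ send the generator to the sum of the translates of the generator over $K_v/J_{0,v}$. Then $\beta\circ\beta'$ is the Hecke operator
$$\varphi=\sum_{g\in K_v/J_{0,v}}gf.$$

\begin{lem} \label{l:L}
The operator $\varphi$ equals $L_v$ times a power of $q_v$.
\end{lem}

\begin{proof}
This is an identity between functions with values in $\mathbb Z[1/p,\mu_p]$, so we may check it over $\Qlb\simeq\mathbb C$.

Let $h_\lambda\in\CH_v$ correspond to the irreducible character of $\cG$ of highest weight $\lambda$. Taking traces of Frobenius in Theorem \ref{t:IW}, we see that $f*h_\lambda$ is supported on $J_vz^\lambda K_v$. Hence
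$$(\varphi*h_\lambda)(1)=[K_v:J_{0,v}]\cdot\delta_{\lambda,0}.$$

Let $P$ be the Poincar\'e polynomial of $\bW$, and put $\Delta(t)=\prod_\alpha(1-q_v^{-1}\alpha(t))$. Macdonald's Plancherel formula \cite{Mac} states that
$$h(1)=P(q_v^{-1})\int\hat h(t)\,\Delta(t)^{-1}\,dt,\qquad h\in\CH_v.$$
Here $\hat h$ is the Satake transform, and $dt$ is the Haar probability measure on the compact form of $\cG$.

So $\hat\varphi/\Delta$ is orthogonal to all non-trivial irreducible characters. It is therefore the constant $[K_v:J_{0,v}]/P(q_v^{-1})$.

The group $J_{0,v}$ is pro-$p$. Up to a power of $q_v$, its index is the order of $G$ over the residue field at $v$, which is $q_v^{\dim G}(1-q_v^{-1})^{\on{rk}G}P(q_v^{-1})$.
\end{proof}

\begin{rem}
The lemma is a form of the known formula for the Whittaker coefficient of a zonal spherical function; compare \cite{LM}.
\end{rem}

\sssec{}

For $\Lambda=\CO/\varpi^n$, Theorem \ref{t:kill} follows from Theorem \ref{t:beta} and Lemma \ref{l:L}.

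Let $\Lambda=\CO$ and $H=H^j_c(W)$ with $j>0$. Since $H/\varpi^n$ embeds in $H^j_c(W/\varpi^n)$, we have $L_vH\subset H':=\bigcap_n\varpi^nH$. We show that $H'=0$.

By Sect.~\ref{sss:finiteness}(b), some $\varpi^c$ kills the torsion of $H$. Take any $\mu$ so large that Sect.~\ref{sss:finiteness}(a) holds for both $W$ and $W/\varpi^{c+1}$, and let $H^{\leq\mu}\subset H$ be the truncation.

An element $a\in H'\cap H^{\leq\mu}$ vanishes in $H^{j,\leq\mu}_c(W/\varpi^{c+1})$. So $a=\varpi^{c+1}a'$ with $a'\in H^{\leq\mu}$. For each $n$ we also have $a=\varpi^{n+c+1}a_n$ with $a_n\in H$, and hence $\varpi^ca'=\varpi^{n+c}a_n$. Thus $\varpi^ca'\in H'\cap H^{\leq\mu}$.

The finitely generated module $H'\cap H^{\leq\mu}$ is therefore $\varpi$-divisible, and so it is zero. As $\mu$ was arbitrary, $H'=0$.

The case $\Lambda=E$ follows by choosing in $W$ a lattice that is a sum of dual Weyl modules. \qed

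\ssec{Proof of Theorem \ref{t:generic}}

\sssec{}

If $q_v\neq1$ in $\Lambda$, then $L_v\notin\fm$, and we conclude by Theorem \ref{t:kill}.

So assume that $\Lambda=\Flb$ and $q_v\equiv1\bmod\ell$. Genericity now says that $\alpha(t)\neq1$ for all $\alpha$. By Sect.~\ref{sss:level}, we may assume that $N$ contains all zeros and poles of $z$ other than $v$, and pass to infinite level along $N$.

Write $X_*$ for the coweight lattice of $T$. Since $q_v=1$, the Iwahori--Hecke algebra is
$$A:=\on{End}(\ind_{I_v}\Lambda)\simeq\Lambda[X_*]\rtimes\bW.$$
Its center is $\CH_v=\Lambda[X_*]^\bW$, and $\Delta\notin\fm$. For a coweight $\nu$ of $G_{\on{ad}}$, put
$$e_\nu=\sum_{w\in\bW}z^{-\nu}wz^\nu\in A.$$
The element $e_0$ is the composite of the natural maps
$$\ind_{I_v}\Lambda\xrightarrow{\on{pr}}\ind_{K_v}\Lambda\xrightarrow{\on{in}}\ind_{I_v}\Lambda.$$

\begin{lem} \label{l:algebra}
The elements $e_\nu$ generate the unit two-sided ideal of $A_\fm$. Moreover, $\on{pr}\circ h\circ\on{in}=1$ for some $h\in A_\fm$.
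\end{lem}

\begin{proof}
Let $\bW_t$ be the stabilizer of $t$. Choose a lift $\tilde t\in\check T_{\on{sc}}$ of the image of $t$ in $\check T_{\on{ad}}$. Then $w\mapsto w(\tilde t)/\tilde t$ is a homomorphism from $\bW_t$ to the center of $\cG_{\on{sc}}(\Lambda)$.

It is injective. Indeed, by Steinberg's theorem the stabilizer of $\tilde t$ is generated by the reflections $s_\alpha$ with $\alpha(t)=1$, and there are none. So $\bW_t$ is abelian of order prime to $\ell$. Each of its characters has the form $w\mapsto(w\nu-\nu)(t)$ for some $\nu$.

A simple $A$-module over $\fm$ is induced from a character of $X_*\rtimes\bW_t$ extending $t$. For a suitable $\nu$, its restriction to $z^{-\nu}\bW z^\nu$ is therefore the permutation module on $\bW/\bW_t$. On this module $e_\nu\neq0$, since $\ell\nmid|\bW_t|$. This proves the first assertion.

For $h\in\Lambda[X_*]$ we have $\on{pr}\circ h\circ\on{in}=\sum_ww(h)$. This can be made non-zero at $t$, again because $\ell\nmid|\bW_t|$.
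\end{proof}

\begin{lem} \label{l:projective}
Let $\sigma$ be a projective smooth representation and $\gamma:\sigma\to\ind_{I_v}\Lambda$ a map. Then $e_\nu\Delta\gamma$ induces zero on $H^j_c(W,-)$ for all $\nu$ and all $j>0$.
\end{lem}

\begin{proof}
Conjugation by $z^\nu$ is an automorphism of $G$ over $X-N-v$. It acts on the tower of stacks of shtukas with level along $N\cup v$. By transport of structure we may assume $\nu=0$.

The space $\on{Hom}(\ind_{I_v}\Lambda,\ind_{K_v}\Lambda)=(\ind_{K_v}\Lambda)^{I_v}$ is a free $\Lambda[X_*]$-module on $\on{pr}$. The monomials correspond to the $I_v$-orbits on $G(F_v)/K_v$.

The vector $f$ is the Whittaker function on the finite flag variety $K'_v/I'_v$, pulled back to the $K'_v$-orbit of the base point. Average it over the pro-$p$ radical of $I'_v$. The result is $I'_v$-invariant, equals $1$ at the base point, and sums to zero along the fibers of each $\pi_s$. So it takes the value $(-1)^{|w|}$ on the orbit of $z^{w\rho-\rho}$.

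After conjugating $I'_v$ to $I_v$, this is the Weyl denominator up to a unit, and it divides $\Delta$. Hence the image of $\on{pr}\circ\Delta$ lies in the image of $\beta$.

As $\sigma$ is projective, $\on{pr}\circ\Delta\circ\gamma$ factors through $\beta$. Now apply Theorem \ref{t:beta}.
\end{proof}

\sssec{}

Put $H^j=H^j_c(W,\ind_{I_v}\Lambda)$. By Lemma \ref{l:algebra}, $H^j_c(W)_\fm$ is a direct summand of $H^j_\fm$. Suppose that $H^j_\fm\neq0$ for some $j>0$, and take the largest such $j$.

Let $I_1\subset I_v$ be the normal subgroup of pro-order prime to $\ell$ such that $I_v/I_1$ is an $\ell$-group. The representation $\sigma=\ind_{I_1}\Lambda$ is projective. Let $\gamma:\sigma\to\ind_{I_v}\Lambda$ be the natural surjection.

The double cosets $I_1z^\lambda I_1$ define an action on $\sigma$ of the monoid of dominant coweights. This action commutes with $I_v/I_1$. The powers of the augmentation ideal of $\Lambda[I_v/I_1]$ give a finite filtration of $\ker\gamma$ by sums of copies of $\ind_{I_v}\Lambda$. On these the monoid acts through $X_*\subset A$.

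Localize at a character $t'$ of this monoid with $t'\in\bW t$. By the maximality of $j$, the group $H^{j+1}_c(W,\ker\gamma)_{t'}$ vanishes. So $\gamma$ is surjective onto $H^j_{t'}$. This holds for all such $t'$, and hence the image of $\gamma$ generates $H^j_\fm$ over $A_\fm$.

Apply Lemma \ref{l:projective} to the maps $h\gamma$ with $h\in A$. Since $\Delta$ is invertible in $A_\fm$, every $e_\nu$ acts by zero on $H^j_\fm$. By Lemma \ref{l:algebra}, $H^j_\fm=0$, a contradiction. \qed

\ssec{Proof of Corollary \ref{c:tempered}}

\sssec{}

The ideal $\fm$ is generic, so the case $j>0$ is contained in Theorem \ref{t:generic}.

Let $j<0$. By Theorem \ref{t:smooth} and fusion, we may assume that there is one leg and compute on the fiber over $v$. Normalize $\CS_W$ to be pure of weight $0$. By Deligne's theorem on weights, every class in $H^j_c(W)$ is killed by a polynomial in $\on{Frob}_v$ whose roots have absolute value $\leq q_v^{j/2}<1$.

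On the other hand, by the Eichler--Shimura relation \cite[Propositions 6.2 and 7.1]{LaV}, $\on{Frob}_v$ satisfies a monic polynomial over $\CH_v$. Modulo $\fm$, its roots are values of characters of $\check T$ at $t$, and so have absolute value $1$.

The resultant of the two polynomials kills the class and does not lie in $\fm$. Hence $H^j_c(W)_\fm=0$.

\sssec{}

Finally, consider an elliptic parameter that occurs in the cohomology. Its abelianization has finite order, because we have divided by $\Xi$. So in any representation of $\cG$, its irreducible constituents have determinants of finite order. They are pure of weight $0$ by \cite[Th\'eor\`eme VII.6]{LaL}, and the first assertion applies. \qed

\end{document}
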